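\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\HNN}{\operatorname{HNN}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\m}{\operatorname{m}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vphi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
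\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf HNN extensions over amenable normal subgroups \vspace{0.5ex}\\ and unique Cartan decomposition of II$_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that $\rL^\infty(X) \rtimes \Gamma$ has a unique Cartan subalgebra, for all free ergodic probability measure preserving actions of a family of HNN extensions $\Gamma = \HNN(H,\Sigma,\theta)$ in which no finite intersection of conjugates of $\Sigma$ needs to be finite. The subgroup $\Sigma$ can even be infinite, amenable and normal. This disproves the conjecture of Popa and Vaes that groups with an infinite amenable normal subgroup are never Cartan-rigid. When $\Sigma$ is virtually polycyclic, we show on the other hand that the finite intersection condition is necessary.
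\end{abstract}

\section{Introduction and statement of main results}

A free ergodic probability measure preserving (p.m.p.) action $\Gamma \actson (X,\mu)$ of an infinite countable group gives rise to the II$_1$ factor $\rL^\infty(X) \rtimes \Gamma$ and its Cartan subalgebra $\rL^\infty(X)$. If there is no other Cartan subalgebra up to unitary conjugacy, the orbit equivalence relation can be read off from the factor. As in \cite{PV11}, the group $\Gamma$ is called \emph{Cartan-rigid} if this uniqueness holds for all its free ergodic p.m.p.\ actions.

Given a countable group $H$, a subgroup $\Sigma < H$ and an injective homomorphism $\theta : \Sigma \to H$, consider the HNN extension
$$\Gamma = \HNN(H,\Sigma,\theta) = \langle H,t \mid t w t^{-1} = \theta(w) \text{ for all } w \in \Sigma \rangle \; .$$
Fima and Vaes \cite[Theorem 1.1]{FV10} proved that all group measure space factors of $\Gamma$ have a unique \emph{group measure space} Cartan subalgebra, under three hypotheses. The group $H$ contains a non-amenable subgroup with the relative property (T) or two commuting non-amenable subgroups, the group $\Sigma$ is amenable, and
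\begin{equation}\label{eq.finite}
\text{there are } g_1,\ldots,g_n \in \Gamma \text{ such that } \bigcap_{i=1}^n g_i \Sigma g_i^{-1} \text{ is finite.}
\end{equation}
After the work of Popa and Vaes \cite{PV11} and Ioana \cite{Io12}, the first two hypotheses were removed by Dabrowski and Ioana \cite[Corollary 1.7]{DI12}, see also \cite{Va13}: if $\Sigma \neq H \neq \theta(\Sigma)$, then \eqref{eq.finite} implies that $\Gamma$ is Cartan-rigid. Other known Cartan-rigid groups include non-elementary hyperbolic groups \cite{PV12}, many relatively hyperbolic groups \cite{CIK13}, and all groups that are both weakly amenable and properly proximal \cite{BIP18}.

This article is about the remaining hypothesis \eqref{eq.finite}. It cannot simply be deleted, since a semidirect product with an infinite abelian normal subgroup is never Cartan-rigid, see \cite{OP08} and \cite[Section 5.5]{PV09}. Popa and Vaes conjectured in the introduction of \cite{PV11} that no group with an infinite amenable normal subgroup is Cartan-rigid. For such groups uniqueness was known for particular actions, notably for the Bernoulli actions of all non-amenable groups by the recent theorem of Zhao \cite{Zh26}. One is thus led to expect that \eqref{eq.finite} is necessary for Cartan-rigidity whenever $\Sigma$ is amenable. We prove that this is false, even when $\Sigma$ is normal.

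Our replacement for \eqref{eq.finite} involves proper proximality (see Section \ref{sec.pp}) and a weakening of the complete metric approximation property (CMAP) that we call the \emph{lacunary approximation property}. It asks for finitely supported multipliers that tend to $1$ and are contractive on $\rL^1$ up to an additive error, which must be very small in terms of the size of the support (see Definition \ref{def.LAP}).

\begin{theorem}\label{thm.HNN}
Let $\Gamma = \HNN(H,\Sigma,\theta)$ with $\Sigma \neq H \neq \theta(\Sigma)$. Assume that there are $g_1,\ldots,g_n \in \Gamma$ such that $\bigcap_{i=1}^n g_i \Sigma g_i^{-1}$ is either finite, or contained in a subgroup $G < \Gamma$ that is properly proximal and has the lacunary approximation property. Then $\Gamma$ is Cartan-rigid.
\end{theorem}

The interest of the new hypothesis is that it allows for infinite amenable normal subgroups.

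\begin{theorem}\label{thm.example}
There is a properly proximal group $G = \Sigma \rtimes \F_2$ with the lacunary approximation property, such that $G$ has three generators and $\Sigma$ is an infinite locally finite $2$-group. It has the following properties.
\begin{enumerate}
\item The group $G$ is Cartan-rigid and $\rL G$ has no Cartan subalgebra.
\item For every countable group $H$ containing $G$ and every injective homomorphism $\theta : \Sigma \to H$, the group $\HNN(H,\Sigma,\theta)$ is Cartan-rigid.
\end{enumerate}
In particular, there are Cartan-rigid groups with an infinite amenable normal subgroup.
\end{theorem}

The group $G$ is itself an HNN extension of $\Sigma \rtimes \Z$ over $\Sigma$. Taking $H = G \times \operatorname{SL}_3(\Z)$ and $\theta = \id$, we obtain a Cartan-rigid HNN extension that satisfies the first two hypotheses of \cite[Theorem 1.1]{FV10} and in which $\Sigma$ is infinite and normal.

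For small $\Sigma$ the expected answer is the right one, and we get a complete classification. The new part of the following statement is the necessity.

\begin{theorem}\label{thm.poly}
Let $\Gamma = \HNN(H,\Sigma,\theta)$ with $\Sigma$ virtually polycyclic. Then $\Gamma$ is Cartan-rigid if and only if $\Sigma \neq H \neq \theta(\Sigma)$ and \eqref{eq.finite} holds.
\end{theorem}

Here ``virtually polycyclic'' cannot be replaced by ``abelian'', see Remark \ref{rem.abelian}. We do not obtain a characterization for arbitrary amenable $\Sigma$. Also, the group $G$ that we construct is not finitely presented, and the conjecture of Popa and Vaes remains open for finitely presented groups.

The arguments of \cite{PV11,PV12,Io12,Va13} show that every \emph{amenable} regular subalgebra of the crossed product embeds into $\rL^\infty(X)$. Such an argument cannot give Theorem \ref{thm.example}, because $\rL^\infty(X) \rtimes \Sigma$ is amenable and regular. We use the commutativity of a Cartan subalgebra $B$ in a quantitative way: two finite partitions in $B$, with $r$ and $s$ elements, have a common refinement with at most $rs$ elements. Together with an energy increment argument in the style of Szemer\'edi's regularity lemma, this produces a partition of controlled size that a given finitely supported multiplier cannot distinguish from its translates under the normalizer of $B$. On such a partition the additive error is harmless, and we can adapt the weak compactness method of \cite{OP07,PV11,BIP18}. This is done in Section \ref{sec.main}. The group $G$ is a variant of the elementary amenable lacunary hyperbolic groups of Ol'shanskii, Osin and Sapir \cite{OOS07}, with $\Z$ replaced by $\F_2$.

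\section{Preliminaries}

All groups that act are countable, probability spaces are standard and tracial von Neumann algebras have separable predual.

\subsection{Intertwining by bimodules}\label{sec.intertwine}

Let $(M,\tau)$ be a tracial von Neumann algebra with von Neumann subalgebras $P \subset pMp$ and $Q \subset qMq$. One writes $P \prec_M Q$ if the following equivalent conditions hold, see \cite[Theorem 2.1 and Corollary 2.3]{Po03}.
\begin{enumerate}
\item[(I1)] There are projections $p_0 \in P$, $q_0 \in Q$, a normal unital $*$-homomorphism $\psi : p_0Pp_0 \to q_0Qq_0$ and a non-zero partial isometry $v \in p_0Mq_0$ with $xv = v\psi(x)$ for all $x \in p_0Pp_0$.
\item[(I2)] There are a projection $r \in \M_d(\C) \ot Q$, a normal unital $*$-homomorphism $\psi : P \to r(\M_d(\C) \ot Q)r$ and a non-zero $V \in (\M_{1,d}(\C) \ot M)r$ with $xV = V\psi(x)$ for all $x \in P$.
\item[(I3)] No sequence of unitaries $v_n \in P$ satisfies $\|E_Q(q x v_n y q)\|_2 \to 0$ for all $x,y \in M$.
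\end{enumerate}
If $q=1$, they are also equivalent to the existence of a non-zero $P$-central vector in $p\rL^2(\langle M,e_Q\rangle)p$. Two Cartan subalgebras $A,B$ of a II$_1$ factor $M$ are unitarily conjugate exactly when $B \prec_M A$, by \cite[Theorem A.1]{Po01}.

\subsection{Crossed products and multipliers}

Let $(\si_g)_{g \in G}$ be a trace preserving action of $G$ on $(N,\tau)$. We write the Fourier expansion of $x \in N \rtimes G$ as $x = \sum_g x_g u_g$, with $x_g = E_N(xu_g^*)$. By a \emph{multiplier} we mean a finitely supported function $\vphi : G \to [-1,1]$ with $\vphi(g^{-1}) = \vphi(g)$. It defines the $N$-bimodular map
$$\m_\vphi : N \rtimes G \to N \rtimes G : \m_\vphi(x) = \sum_g \vphi(g) x_g u_g \; ,$$
which commutes with the adjoint and satisfies $\tau \circ \m_\vphi = \vphi(e)\tau$. Its norm, both on $N \rtimes G$ and on $\rL^1(N \rtimes G)$, is at most the Herz--Schur norm $\|\vphi\|_{\rm cb}$.

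The group $G$ has the CMAP if there are multipliers $\vphi_k \to 1$ pointwise with $\|\vphi_k\|_{\rm cb} \leq 1$. This agrees with the usual definition, since one can normalize, take real parts and symmetrize. Groups acting properly on a locally finite tree have the CMAP, and the CMAP passes to increasing unions, see \cite[Section 12.3]{BO08}.

\subsection{Square roots}

For positive elements $S,T$ of a tracial von Neumann algebra $M$, the Powers--St{\o}rmer inequality says that $\|S^{1/2} - T^{1/2}\|_2^2 \leq \|S-T\|_1$. We need the following well known consequence.

\begin{lemma}\label{lem.PS}
If $S,T \in M$ are positive and $x \in M$ satisfies $\|x\| \leq 1$, then
$$\|xS^{1/2} - T^{1/2}x\|_2^2 \leq 2\|xS - Tx\|_1 \; .$$
\end{lemma}
\begin{proof}
Put $y = \bigl(\begin{smallmatrix} 0 & x^* \\ x & 0\end{smallmatrix}\bigr)$ and $h = \bigl(\begin{smallmatrix} S & 0 \\ 0 & T\end{smallmatrix}\bigr)$. We have $|s-t|^2 \leq 2|e^{is} - e^{it}|^2$ for $s,t \in [-1,1]$. Apply this to the joint spectral measure of left and right multiplication by $y$. We get
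$$\|[y,h^{1/2}]\|_2^2 \leq 2\|[e^{iy},h^{1/2}]\|_2^2 \leq 2\|e^{iy}he^{-iy} - h\|_1 \leq 2\|[y,h]\|_1 \; ,$$
which is the required inequality.
\end{proof}

\subsection{Proper proximality}\label{sec.pp}

Denote by $\bS(G) \subset \ell^\infty(G)$ the C$^*$-algebra of functions $f$ such that $f(\,\cdot\, h) - f \in c_0(G)$ for all $h \in G$. An infinite group $G$ is \emph{properly proximal} if $\bS(G)$ has no state that is invariant under left translations. This is one of the equivalent formulations in \cite[Theorem 4.3]{BIP18}, and the only one that we use. We verify it through the following standard criterion, modeled on the treatment of wreath products in \cite[Section 15.3]{BO08}.

\begin{lemma}\label{lem.pp}
Let $\Lambda < G$ be a non-amenable subgroup. Assume that there are non-zero positive elements $\nu_g \in \ell^1(\Lambda)$, $g \in G$, such that $\|\nu_g\|_1 \to \infty$ as $g \to \infty$ and
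$$\sup_{g \in G} \|\nu_{sg} - s \cdot \nu_g\|_1 < \infty \quad , \quad \sup_{g \in G} \|\nu_{gh} - \nu_g\|_1 < \infty$$
for all $s$ in a generating set of $\Lambda$ and all $h$ in a generating set of $G$. Then $G$ is properly proximal.
\end{lemma}
\begin{proof}
Both suprema are then finite for all $s \in \Lambda$ and $h \in G$. The probability measures $\mu_g = \nu_g/\|\nu_g\|_1$ therefore satisfy $\|\mu_{sgh} - s \cdot \mu_g\|_1 \to 0$ as $g \to \infty$. So $\Phi(f)(g) = \int f \, d\mu_g$ defines a unital positive map $\Phi : \ell^\infty(\Lambda) \to \bS(G)$ that is $\Lambda$-equivariant modulo $c_0(G)$. An invariant state on $\bS(G)$ vanishes on $c_0(G)$, so that its composition with $\Phi$ would be an invariant mean on $\Lambda$.
\end{proof}

\section{The lacunary approximation property}

Throughout the article, we put $\delta(n) = \exp(-\exp(n^6))$. We make no attempt to optimize this function.

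\begin{definition}\label{def.LAP}
A multiplier $\vphi$ on $G$ is called \emph{$\delta$-contractive} if for every trace preserving action $G \actson (N,\tau)$ we have
$$\|\m_\vphi(x)\|_1 \leq \|x\|_1 + \delta \|x\| \quad\text{for all}\;\; x \in N \rtimes G \; .$$
We say that $G$ has the \emph{lacunary approximation property} if there are multipliers $\vphi_k \to 1$ pointwise such that $\vphi_k$ is $\delta(|\supp \vphi_k|)$-contractive for every $k$.
\end{definition}

The CMAP implies the lacunary approximation property. By the next lemma, the latter also holds for sufficiently fast limits of groups with the CMAP.

\begin{lemma}\label{lem.transfer}
Let $\psi$ be a multiplier on a group $G_0$ with $\|\psi\|_{\rm cb} \leq 1$, and let $\delta > 0$. There is a finite set $E \subset G_0$ containing $\supp \psi$ with the following property. If $\pi : G_0 \to G$ is a homomorphism that is injective on $E$, then the multiplier $\vphi$ given by $\vphi(\pi(g)) = \psi(g)$ for $g \in \supp \psi$, and $\vphi = 0$ elsewhere, is $\delta$-contractive.
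\end{lemma}
\begin{proof}
Put $S = \supp \psi \cup \{e\}$. Choose an integer $d \geq 1/\delta$ and a polynomial $R$ of degree at most $d$ such that $|R(s^2) - s| \leq \delta/4$ for all $s \in [0,|S|]$. We show that $E = S^{2d}$ works.

Take $G \actson (N,\tau)$ and let $G_0$ act on $N$ through $\pi$. Then $\pi$ induces a $*$-homomorphism between the algebraic crossed products, which preserves the trace of all elements supported in $E$. So for every $y \in N \rtimes G_0$ that is supported in $S$,
\begin{equation}\label{eq.moments}
\tau(|\pi(y)|^{2j}) = \tau(|y|^{2j}) \quad\text{for}\;\; j = 0,\ldots,d \; .
\end{equation}
Let $x \in N \rtimes G$ with $\|x\| \leq 1$ and put $y = \sum_{g \in S} \psi(g) x_{\pi(g)} u_g \in N \rtimes G_0$. We have $\pi(y) = \m_\vphi(x)$, and both $y$ and $\pi(y)$ have norm at most $|S|$. By \eqref{eq.moments} and the choice of $R$,
$$\|\m_\vphi(x)\|_1 \leq \|y\|_1 + \delta/2 \; .$$
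Take a unitary $z \in N \rtimes G_0$ with $\|y\|_1 = \tau(yz^*)$. Comparing Fourier coefficients, we get $\tau(yz^*) = \tau\bigl(x \, \pi(\m_\psi(z))^*\bigr)$. By \eqref{eq.moments}, we have $\|\pi(\m_\psi(z))\|_{2d} = \|\m_\psi(z)\|_{2d} \leq 1$. Let $r$ be the exponent conjugate to $2d$. The inequalities of H\"older and Young give
$$\|y\|_1 \leq \|x\|_r \leq \|x\|_1^{1 - 1/(2d)} \leq \|x\|_1 + \frac{1}{2d} \leq \|x\|_1 + \frac{\delta}{2} \; .$$
This proves the lemma.
\end{proof}

\section{Abelian subalgebras with a large normalizer}\label{sec.main}

The following is our main technical result. When $B \subset qMq$ is an abelian von Neumann subalgebra and $\al \in \Aut(B)$, we say that $x \in qMq$ \emph{implements} $\al$ if $xb = \al(b)x$ for all $b \in B$.

\begin{theorem}\label{thm.tech}
Let $G$ be a properly proximal group with the lacunary approximation property and let $G \actson (X,\mu)$ be any p.m.p.\ action. Put $A = \rL^\infty(X)$ and $M = A \rtimes G$. Let $q \in M$ be a non-zero projection and $B \subset qMq$ an abelian von Neumann subalgebra. Denote by $Q \subset qMq$ the von Neumann algebra generated by all elements that implement an automorphism of $B$.

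If $\rL G \prec_M Q$, then $B \prec_M A$.
\end{theorem}

We keep these notations during the whole section. Fix $\vphi_k$ as in Definition \ref{def.LAP} and write $\m_k = \m_{\vphi_k}$, $F_k = \supp \vphi_k$ and $n_k = |F_k|$. Since $G$ is infinite, $n_k \to \infty$, and we may assume that $n_k \geq 1$ for all $k$. Note that $\|\m_k(x) - x\|_2 \to 0$ for all $x \in M$.

\subsection{Small partitions}

A \emph{partition} is a finite set of non-zero projections in $B$ with sum $q$. A sequence of partitions $(\cP_k)$ is called \emph{small} if $\delta(n_k) |\cP_k| \to 0$. For elements $x_p,y_p$ that depend on $k$ and on $p \in \cP_k$, and for $i = 1,2$, we write
$$x_p \sim_i y_p \quad\text{if}\quad \lim_k \sum_{p \in \cP_k} \|x_p - y_p\|_i^i = 0 \; .$$
For every projection $p$, we put
$$\eta_p = |\m_k(p)|^{1/2} \; ,$$
leaving the dependence on $k$ implicit. Since $\m_k(p)$ is self-adjoint, $\eta_p^2 - \m_k(p)$ is positive and
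\begin{equation}\label{eq.negative}
\|\eta_p^2 - \m_k(p)\|_1 = \|\m_k(p)\|_1 - \vphi_k(e)\tau(p) \leq (1 - \vphi_k(e))\tau(p) + \delta(n_k) \; .
\end{equation}
So for every small sequence $(\cP_k)$,
\begin{equation}\label{eq.tracial}
\eta_p^2 \sim_1 \m_k(p) \quad\text{and}\quad \Bigl\| \sum_{p \in \cP_k} \eta_p^2 - q \Bigr\|_1 \to 0 \; .
\end{equation}
The first lemma is a variant of the argument by which Ozawa and Popa \cite[Theorem 3.5]{OP07} deduce weak compactness from the CMAP.

\begin{lemma}\label{lem.equiv}
Let $(\cP_k)$ be small and assume that $x$ implements $\al \in \Aut(B)$. Then $x \eta_p \sim_2 \eta_{\al(p)} x$.
\end{lemma}
\begin{proof}
We first prove that
\begin{equation}\label{eq.module}
\m_k(up) \sim_1 u \m_k(p) \quad\text{for all}\;\; u \in M \; .
\end{equation}
We may assume that $u$ is unitary. In the crossed product $\M_2(\C) \ot M = (\M_2(\C) \ot A) \rtimes G$, consider the projections
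$$\widetilde{p} = \frac12 \begin{pmatrix} p & pu^* \\ up & upu^* \end{pmatrix} \quad\text{and}\quad z = \frac12 \begin{pmatrix} 1 & -u^* \\ -u & 1 \end{pmatrix} \; .$$
The sum of the $\widetilde{p}$, $p \in \cP_k$, equals $\widetilde{q}$, and $z\widetilde{q} = 0$. Put $S_p = \m_k(\widetilde{p})$. Applying \eqref{eq.negative} in $\M_2(\C) \ot M$, we get $S_p \sim_1 |S_p|$. Also $\sum_p \tau(zS_p) = \tau(z \m_k(\widetilde{q})) \to 0$. Therefore
$$\sum_p \bigl\| z |S_p| \bigr\|_1 \leq \Bigl(\sum_p \tau(z|S_p|)\Bigr)^{1/2} \Bigl(\sum_p \tau(|S_p|)\Bigr)^{1/2} \to 0 \; ,$$
so that $zS_p \sim_1 0$. The lower left entry of $4zS_p$ is $\m_k(up) - u\m_k(p)$, and \eqref{eq.module} follows.

The sequence $(\al(\cP_k))$ is small as well. Using \eqref{eq.tracial}, \eqref{eq.module} and the adjoint of \eqref{eq.module}, we find
$$x\eta_p^2 \sim_1 x\m_k(p) \sim_1 \m_k(xp) = \m_k(\al(p)x) \sim_1 \m_k(\al(p))x \sim_1 \eta_{\al(p)}^2 x \; .$$
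It remains to apply Lemma \ref{lem.PS}.
\end{proof}

\subsection{The energy of a partition}

The Fourier coefficients $p_g$ of a projection $p \in M$ are functions on $X$. The Cauchy--Schwarz inequality for $E_A$ gives
\begin{equation}\label{eq.CS}
|p_g|^2 \leq p_e \, \si_g(p_e) \; .
\end{equation}
With the convention $0/0 = 0$, we define the \emph{energy} of a partition $\cP$ as
$$\cE_k(\cP) = \sum_{g \in F_k} \sum_{p \in \cP} \int_X \frac{|p_g|^2}{p_e} \, d\mu \; .$$
By \eqref{eq.CS}, we have $0 \leq \cE_k(\cP) \leq n_k$. If $\cQ$ refines $\cP$, then $p_g$ is the sum of the $r_g$ over all $r \in \cQ$ with $r \leq p$. Expanding the square gives
\begin{equation}\label{eq.increment}
\cE_k(\cQ) - \cE_k(\cP) = \sum_{g \in F_k} \sum_{p \in \cP} \; \sum_{r \in \cQ, \, r \leq p} \int_X r_e \, \Bigl| \frac{r_g}{r_e} - \frac{p_g}{p_e} \Bigr|^2 \, d\mu \; .
\end{equation}
In particular, the energy increases under refinement.

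Recall that $\langle M,e_A \rangle$ is the commutant of the right action of $A$ on $\rL^2(M)$. To a partition $\cP$ we associate the positive functionals
$$\om_k^{\cP} : \langle M,e_A \rangle \to \C : \om_k^{\cP}(T) = \sum_{p \in \cP} \langle T\eta_p,\eta_p \rangle \; .$$
The key point is that they hardly change under a refinement that adds little energy.

\begin{lemma}\label{lem.stable}
Let $(\cQ_k)$ be small. Assume that $\cQ_k$ refines $\cP_k$ and that $\cE_k(\cQ_k) - \cE_k(\cP_k) \leq n_k^{-4}$ for all large $k$. Then $\|\om_k^{\cQ_k} - \om_k^{\cP_k}\| \to 0$.
\end{lemma}
\begin{proof}
In this proof, $r$ runs over $\cQ_k$ and $p$ runs over $\cP_k$. When both occur in a formula, it is understood that $r \leq p$. Choose positive functions $a_r \in A$ such that $\sum_{r \leq p} a_r^2 = 1$ for every $p$, and $a_r^2 = r_e/p_e$ wherever $p_e > 0$. We prove that
\begin{equation}\label{eq.goal}
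\eta_r \sim_2 \eta_p a_r \; .
\end{equation}
This implies the lemma, because $\sum_{r \leq p} \langle T(\eta_p a_r),\eta_p a_r \rangle = \langle T\eta_p,\eta_p \rangle$ for all $T \in \langle M,e_A \rangle$.

{\bf Step 1.} By \eqref{eq.increment} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.first}
\sum_{g \in F_k} \sum_r \|r_g - a_r^2 p_g\|_1 \leq (n_k \cdot n_k^{-4})^{1/2} = n_k^{-3/2} \; .
\end{equation}
The functions in \eqref{eq.first} are the Fourier coefficients of $r - a_r^2 p$. Since $F_k = F_k^{-1}$, the same bound holds for the Fourier coefficients $r_g - \si_g(a_r^2)p_g$ of the adjoint $r - pa_r^2$. For $g \in G$, define
$$d_{p,g} = \Bigl( \sum_{r \leq p} (a_r - \si_g(a_r))^2 \Bigr)^{1/2} \in A \; .$$
We have $d_{p,g}^2 \leq \sum_{r \leq p} |a_r^2 - \si_g(a_r^2)| \leq 2$. So the two bounds together give $\sum_{g \in F_k} \sum_p \int |p_g| \, d_{p,g}^2 \, d\mu \leq 2n_k^{-3/2}$. By \eqref{eq.CS}, also $\sum_{g \in F_k} \sum_p \|p_g\|_1 \leq n_k$. Another application of the Cauchy--Schwarz inequality yields
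\begin{equation}\label{eq.second}
\sum_{g \in F_k} \sum_p \int_X |p_g| \, d_{p,g} \, d\mu \leq \sqrt{2} \, n_k^{-1/4} \; .
\end{equation}

{\bf Step 2.} We prove that $a_r \eta_p \sim_2 \eta_p a_r$. Take independent real standard Gaussian variables $\xi_r$ and define the random unitaries $U_p = \exp(i\sum_{r \leq p} \xi_r a_r) \in A$. Pointwise on $X$, we have $\E |U_p \si_g(U_p^*) - 1|^2 = 2 - 2\exp(-d_{p,g}^2/2)$. Since $d_{p,g}^2 \leq 2$, it follows that
\begin{equation}\label{eq.gauss}
\tfrac12 \, d_{p,g}^2 \leq \E |U_p \si_g(U_p^*) - 1|^2 \leq d_{p,g}^2 \; .
\end{equation}
For every $x \in M$, the Fourier coefficients of $U_p x U_p^* - x$ are $(U_p\si_g(U_p^*) - 1)x_g$. We use the first inequality in \eqref{eq.gauss}, then the Powers--St{\o}rmer inequality, and then the second inequality in \eqref{eq.gauss}:
\begin{align*}
\sum_{r \leq p} \|[a_r,\eta_p]\|_2^2 &= \sum_{g \in G} \int_X |(\eta_p)_g|^2 \, d_{p,g}^2 \, d\mu \leq 2 \, \E \|U_p\eta_pU_p^* - \eta_p\|_2^2 \\
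&\leq 2 \, \E \|U_p\eta_p^2U_p^* - \eta_p^2\|_1 \\
&\leq 4\|\eta_p^2 - \m_k(p)\|_1 + 2 \sum_{g \in F_k} \int_X |p_g| \, d_{p,g} \, d\mu \; .
\end{align*}
By \eqref{eq.tracial} and \eqref{eq.second}, the sum over $p$ of the right hand side tends to $0$.

{\bf Step 3.} Put $\zeta_r = a_r^{1/2}\eta_p a_r^{1/2} \geq 0$. Since $|\sqrt{st} - t| \leq |s-t|$ for all $s,t \geq 0$, a comparison of Fourier coefficients shows that $\|\zeta_r - \eta_p a_r\|_2 \leq \|[a_r,\eta_p]\|_2$. By Step 2,
\begin{equation}\label{eq.zeta}
a_r\eta_p \sim_2 \zeta_r \sim_2 \eta_p a_r \; .
\end{equation}
We claim that
$$\zeta_r^2 \sim_1 a_r\eta_p^2a_r \sim_1 a_r\m_k(p)a_r \sim_1 a_r^2\m_k(p) \sim_1 \m_k(r) \sim_1 \eta_r^2 \; .$$
The first relation follows from \eqref{eq.zeta}, because $\sum_r \|a_r\eta_p\|_2^2 = \sum_p \|\eta_p\|_2^2$ stays bounded. The second follows from \eqref{eq.tracial}, because $\sum_{r \leq p} \|a_r y a_r\|_1 = \|y\|_1$ for the positive element $y = \eta_p^2 - \m_k(p)$. The third follows from \eqref{eq.second}, because $\sum_{r \leq p} a_r |a_r - \si_g(a_r)| \leq d_{p,g}$. The last two follow from \eqref{eq.first} and \eqref{eq.tracial}, respectively.

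The Powers--St{\o}rmer inequality now gives $\zeta_r \sim_2 \eta_r$. Together with \eqref{eq.zeta}, this proves \eqref{eq.goal}.
\end{proof}

Fix partitions $\cR_1 = \{q\}, \cR_2, \ldots$ that generate $B$ and such that $\cR_{i+1}$ refines $\cR_i$.

\begin{lemma}\label{lem.choice}
Let $\Theta < \Aut(B)$ be a countable subgroup. There is a small sequence $(\cP_k)$ such that every $\cR_i$ is refined by $\cP_k$ for all large $k$, and
\begin{equation}\label{eq.invariant}
\|\om_k^{\al(\cP_k)} - \om_k^{\cP_k}\| \to 0 \quad\text{for all}\;\; \al \in \Theta \; .
\end{equation}
\end{lemma}
\begin{proof}
Write $\Theta$ as the union of finite symmetric sets $\{\id\} = \Theta_1 \subset \Theta_2 \subset \cdots$. Let $i(k) \to \infty$ so slowly that $|\cR_{i(k)}| \leq n_k$ and $|\Theta_{i(k)}| \leq n_k$. Fix $k$ and write $n = n_k$. Put $\cP^0 = \cR_{i(k)}$ and let $\cP^{j+1}$ be the coarsest common refinement of the partitions $\al(\cP^j)$, $\al \in \Theta_{i(k)}$. Because $B$ is abelian, this makes sense and $|\cP^{j+1}| \leq |\cP^j|^n$. Hence
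\begin{equation}\label{eq.size}
\log |\cP^j| \leq n^{2n^5} \log n \quad\text{for all}\;\; j \leq 2n^5 \; .
\end{equation}
The energies $\cE_k(\cP^j)$ increase with $j$ and lie in $[0,n]$. So there is an odd $j < 2n^5$ with
$$\cE_k(\cP^{j+1}) - \cE_k(\cP^{j-1}) \leq n^{-4} \; .$$
Put $\cP_k = \cP^j$ and $\cP_k' = \cP^{j-1}$. The bound in \eqref{eq.size} is $o(\exp(n^6))$, so that $(\cP_k)$ is small.

If $\al \in \Theta_{i(k)}$, then $\al(\cP^j)$ refines $\cP^{j-1}$ and is refined by $\cP^{j+1}$. So Lemma \ref{lem.stable} gives $\|\om_k^{\al(\cP_k)} - \om_k^{\cP_k'}\| \to 0$ for every $\al \in \Theta$. This includes $\al = \id$, and \eqref{eq.invariant} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm.tech}}

Assume that $\rL G \prec_M Q$ and $B \not\prec_M A$. We construct an invariant state on $\bS(G)$.

By separability, there is a countable subgroup $\Theta < \Aut(B)$ such that the elements implementing some $\al \in \Theta$ generate $Q$. These elements are closed under products and adjoints, so their linear span is $\|\cdot\|_2$-dense in $Q$. Take $(\cP_k)$ as in Lemma \ref{lem.choice} and write $\om_k = \om_k^{\cP_k}$. Let $P_g \in \langle M,e_A \rangle$ be the projection onto $\rL^2(A)u_g$. We identify $f \in \ell^\infty(G)$ with $\sum_g f(g)P_g$, and put
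$$\cS = \operatorname{span} \{ z f y \mid y,z \in M , f \in \bS(G) \} \subset \langle M,e_A \rangle \; .$$

{\bf Claim 1.} We have $\om_k(P_g) \to 0$ for every $g \in G$.

Fix $i$ and $r \in \cR_i$. For large $k$, the projection $r$ is a sum of elements $p \in \cP_k$. By \eqref{eq.tracial}, we get $\|\sum_{p \leq r} \eta_p^2 - r\|_1 \to 0$. In particular, $\sum_{p \leq r} \|\eta_p - r\eta_p\|_2^2 \to 0$. The Cauchy--Schwarz inequality for $E_A$ gives $|(r\eta_p)_g|^2 \leq E_A(r) \, \si_g(E_A(\eta_p^2))$. Summing over $p \leq r$ and over $r$, we find
$$\limsup_k \om_k(P_g) \leq \sum_{r \in \cR_i} \tau\bigl(E_A(r) \si_g(E_A(r))\bigr) \leq \sum_{r \in \cR_i} \|E_A(r)\|_2^2 = \Bigl\| \sum_{r \in \cR_i} r e_A r \Bigr\|_{2,\Tr}^2 \; .$$
The maps $\xi \mapsto \sum_{r \in \cR_i} r\xi r$ form a decreasing sequence of orthogonal projections on $\rL^2(\langle M,e_A \rangle)$. So $\sum_{r \in \cR_i} re_Ar$ converges to a $B$-central vector in $q\rL^2(\langle M,e_A \rangle)q$. Since $B \not\prec_M A$, this vector is zero and the claim follows.

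{\bf Claim 2.} For all $T \in \cS$, $x \in M$ and $\al \in \Theta$, we have
$$\sum_{p \in \cP_k} \bigl( \langle T(\eta_{\al(p)}x),\eta_p \rangle - \langle T\eta_{\al(p)},\eta_p x^* \rangle \bigr) \to 0 \; .$$
Take $T = zfy$. The expression is bilinear in $(x,y)$. Applying \eqref{eq.tracial} to $(\cP_k)$ and $(\al(\cP_k))$, the $\limsup$ of its absolute value is at most
$$2 \, \|f\| \, \|z\| \, \min\{ \|x\| \, \|y\|_2 \, , \, \|x\|_2 \, \|y\| \} \; .$$
Approximating first $y$ and then $x$ by finite Fourier sums, we may assume that $y = au_g$ and $x = u_h a'$ with $a,a' \in A$. Then
$$f(y\xi x) - f(y\xi)x = y \, f_0(\xi) \, x \quad\text{for all}\;\; \xi \in \rL^2(M) \; ,$$
where $f_0(s) = f(gsh) - f(gs)$. Since $f_0 \in c_0(G)$, Claim 1 and \eqref{eq.invariant} imply that $\sum_p \|f_0(\eta_{\al(p)})\|_2^2 \to 0$. This proves Claim 2.

Let $\om$ be a weak$^*$ limit point of the sequence $\om_k$. By \eqref{eq.tracial}, we have $\om(x) = \tau(qx)$ for all $x \in M$. Take $T \in \cS$ and let $x$ implement $\al \in \Theta$. Using in this order Lemma \ref{lem.equiv}, Claim 2, the adjoint of Lemma \ref{lem.equiv} and \eqref{eq.invariant}, we get up to terms that tend to zero,
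\begin{align*}
\om_k(Tx) = \sum_p \langle T(x\eta_p),\eta_p \rangle &\approx \sum_p \langle T(\eta_{\al(p)}x),\eta_p \rangle \approx \sum_p \langle T\eta_{\al(p)},\eta_p x^* \rangle \\
&\approx \sum_p \langle T\eta_{\al(p)},x^*\eta_{\al(p)} \rangle = \om_k^{\al(\cP_k)}(xT) \approx \om_k(xT) \; .
\end{align*}
So $\om(Tx) = \om(xT)$. For arbitrary $x \in M$, both sides are bounded by $\|T\| \, \|x\|_2$. Therefore
\begin{equation}\label{eq.central}
\om(Tx) = \om(xT) \quad\text{for all}\;\; T \in \cS \; , \; x \in Q \; .
\end{equation}
Since $\rL G \prec_M Q$, we can take $V$ and $\psi$ as in (I2), with $u_gV = V\psi(u_g)$. Define the positive functional
$$\Omega : \bS(G) \to \C : \Omega(f) = (\Tr \ot \om)(V^* f V) \; .$$
We have $\Omega(1) = \tau(VV^*) > 0$. By \eqref{eq.central},
$$\Omega(u_g^* f u_g) = (\Tr \ot \om)\bigl(\psi(u_g)^* \, V^* f V \, \psi(u_g)\bigr) = \Omega(f) \; .$$
Since $u_g^* f u_g = f(g \, \cdot \,)$, this contradicts the proper proximality of $G$. \qed

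\section{Uniqueness of Cartan subalgebras}

We first pass from $G$ to a group that contains $G$. A similar reduction to a subalgebra appears in \cite{CIK13}.

\begin{proposition}\label{prop.subgroup}
Let $\Gamma \actson (X,\mu)$ be a free ergodic p.m.p.\ action. Put $A = \rL^\infty(X)$ and $M = A \rtimes \Gamma$. Let $G < \Gamma$ be a properly proximal subgroup with the lacunary approximation property. Every Cartan subalgebra $B \subset M$ with $B \prec_M A \rtimes G$ is unitarily conjugate to $A$.
\end{proposition}
\begin{proof}
Put $P = A \rtimes G$. By (I1), we have projections $p \in B$, $q \in P$, a normal unital $*$-homomorphism $\psi : Bp \to qPq$ and a non-zero partial isometry $v \in pMq$ with $bv = v\psi(b)$. Since $B$ is maximal abelian, $vv^* \in Bp$ and we may assume that $vv^* = p$. Put $r = v^*v$. The support of $E_P(r)$ commutes with $\psi(Bp)$ and dominates $r$. Cutting down $\psi$, we may assume that this support equals $q$. Since $b = v\psi(b)v^*$, the map $\psi$ is an isomorphism onto $B_0 = \psi(Bp)$.

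Let $Q \subset qPq$ be generated by the elements of $qPq$ that implement an automorphism of $B_0$. If a unitary $w \in pMp$ normalizes $Bp$, then $E_P(v^*wv)$ implements $\psi \circ \operatorname{Ad} w \circ \psi^{-1}$. Since $Bp$ is a Cartan subalgebra of $pMp$, it follows that $E_P(rMr) \subset Q$. So for every unitary $u \in P$,
\begin{equation}\label{eq.overlap}
0 \leq \tau(r u r u^*) = \tau(E_P(rur)u^*) \leq \|E_Q(quq)\|_2 \; .
\end{equation}
We claim that $\rL G \prec_P Q$. Otherwise, take unitaries $v_n \in \rL G$ as in (I3) and put $r_n = v_n r v_n^*$. By \eqref{eq.overlap}, we have $\lim_n \tau(r_m r_n) = 0$ for every $m$. A weak limit point $z$ of the sequence $r_n$ then satisfies $\tau(z^2) = 0$ and $\tau(z) = \tau(r) > 0$. This is absurd, so the claim holds.

By Theorem \ref{thm.tech}, we have $B_0 \prec_P A$. Let $v_0 \in qP$ be a corresponding partial isometry as in (I1). Since $E_P(v_0^* v^* v v_0) = v_0^* E_P(r) v_0 \neq 0$, the product $vv_0$ is non-zero. Its polar part shows that $B \prec_M A$, so that $B$ and $A$ are unitarily conjugate.
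\end{proof}

We use two known results.
\begin{itemize}
\item \cite[Theorem 4.1]{Va13}. Let $M = \HNN(M_0,N,\theta)$ be an HNN extension of tracial von Neumann algebras and $B \subset M$ an amenable von Neumann subalgebra, with normalizer $Q$. Then $B \prec_M N$, or $Q \prec_M M_0$, or $Q$ is amenable relative to $N$ inside $M$.
\item \cite[Proposition 8]{HPV10}. Let $B$ be a Cartan subalgebra of a group measure space II$_1$ factor $M = A \rtimes \Gamma$, and let $\Sigma < \Gamma$. If $B \prec_M A \rtimes \Sigma$, then $B \prec_M A \rtimes \bigcap_{i=1}^n g_i\Sigma g_i^{-1}$ for all $g_1,\ldots,g_n \in \Gamma$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm.HNN}]
We first recall why $\Gamma/H$ has no invariant mean. View $\Gamma/H$ as the vertex set of the Bass--Serre tree. Let $U_\pm$ be the set of vertices whose geodesic to $H$ contains $t^{\pm 1}H$. Then $tU_-$ is the complement of $U_+$, so an invariant mean gives mass $1$ to $U_- \cup U_+$. On the other hand, if $a \in H - \Sigma$ and $b \in H - \theta(\Sigma)$, the four sets $U_-$, $aU_-$, $U_+$, $bU_+$ are disjoint. So there is no such mean.

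Let $\Gamma \actson (X,\mu)$ be free, ergodic and p.m.p. Put $A = \rL^\infty(X)$ and let $B$ be a Cartan subalgebra of $M = A \rtimes \Gamma$. As in \cite[Section 4]{FV10}, the factor $M$ is an HNN extension of $A \rtimes H$ over $A \rtimes \Sigma$. Since $H < \Gamma$ has infinite index, $M \not\prec_M A \rtimes H$. If $M$ were amenable relative to $A \rtimes \Sigma$, there would be an invariant mean on $\Gamma/\Sigma$, and hence on $\Gamma/H$. So the two results above give $B \prec_M A \rtimes \Sigma_0$, where $\Sigma_0 = \bigcap_i g_i\Sigma g_i^{-1}$. If $\Sigma_0$ is finite, then $B \prec_M A$ and we are done. If $\Sigma_0 < G$, we apply Proposition \ref{prop.subgroup}.
\end{proof}

\section{Proof of Theorem \ref{thm.example}}\label{sec.example}

\subsection{The groups}

Let $s_1,s_2$ be free generators of $\F_2$, denote the word length by $|\cdot|$ and put $D_j = \{h \in \F_2 \mid |h| \leq j\}$. Put $G_0 = \langle a \mid a^2 \rangle * \F_2$ and $a_h = hah^{-1}$ for $h \in \F_2$. Then $G_0 = \Sigma_0 \rtimes \F_2$, where $\Sigma_0$ is the free product of the groups $\langle a_h \rangle \cong \Z/2\Z$. We denote the lower central series of a group $L$ by $\gamma_1(L) = L$ and $\gamma_{c+1}(L) = [\gamma_c(L),L]$.

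Let $1 \leq c_1 \leq c_2 \leq \cdots$ be integers. For $1 \leq k \leq \infty$, define $G_k$ as the quotient of $G_0$ by the normal closure of the subgroups
$$\gamma_{c_j+1}\bigl(\langle a_h \mid h \in D_j \rangle\bigr) \; , \quad\text{for all integers $j$ with}\;\; 1 \leq j \leq k \; .$$
Then $G_k = \Sigma_k \rtimes \F_2$. For $D \subset \F_2$, we write $\Sigma_k(D) = \langle a_h \mid h \in D \rangle < \Sigma_k$. So $\Sigma_k$ is the largest quotient of $\Sigma_0$ in which $\Sigma_k(hD_j)$ is nilpotent of class at most $c_j$ for all $h \in \F_2$ and $j \leq k$. It follows that for every $D$ there is a retraction
$$\pi_D : \Sigma_k \to \Sigma_k(D) : \pi_D(a_h) = \begin{cases} a_h &\text{if } h \in D \; , \\ e &\text{if } h \notin D \; . \end{cases}$$
We put $G = G_\infty$ and $\Sigma = \Sigma_\infty$. A nilpotent group generated by finitely many involutions is a finite $2$-group. So $\Sigma$ is a locally finite $2$-group. It is infinite, because it surjects onto $\bigoplus_{\F_2} \Z/2\Z$.

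\begin{lemma}\label{lem.Gpp}
For every choice of $(c_j)$, the group $G$ is properly proximal.
\end{lemma}
\begin{proof}
Since $\pi_D \circ \pi_{D'} = \pi_{D \cap D'}$, we have $\Sigma(D) \cap \Sigma(D') = \Sigma(D \cap D')$. So for every $w \in \Sigma$, there is a smallest finite set $D(w)$ with $w \in \Sigma(D(w))$. For $g = wh$ with $w \in \Sigma$ and $h \in \F_2$, let $C(g)$ be the vertex set of the subtree of the Cayley tree of $\F_2$ spanned by $D(w) \cup \{e,h\}$.

We have $ga = wa_h h$ and $D(wa_h) \cup \{h\} = D(w) \cup \{h\}$, so that $C(ga) = C(g)$. For $s \in \{s_1,s_2\}$, the sets $C(gs)$ and $C(g)$ agree outside $\{h,hs\}$, while $C(sg)$ and $sC(g)$ agree outside $\{e,s\}$. Finally, if $|C(g)| \leq j$, then $g$ belongs to the finite set $\Sigma(D_j)D_j$. So Lemma \ref{lem.pp} applies to $\Lambda = \F_2$ and the indicator functions $\nu_g = 1_{C(g)}$.
\end{proof}

\begin{lemma}\label{lem.Gk}
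Let $1 \leq k < \infty$. Then $G_k$ has the CMAP and $\bigcap_c \gamma_c(\Sigma_k) = \{e\}$.
\end{lemma}
\begin{proof}
Consider the finite group $V = \Sigma_k(D_k)$. Let $\widetilde{G}$ be the HNN extension of $V$ with two stable letters $s_1,s_2$, where $s_i$ conjugates $V \cap s_i^{-1}Vs_i$ onto $s_iVs_i^{-1} \cap V$ in the same way as in $G_k$. There is a natural homomorphism $\widetilde{G} \to G_k$. By induction on $|h|$, the equality $ha_eh^{-1} = a_h$ holds in $\widetilde{G}$ for all $h \in D_k$. All defining relations of $G_k$ are relations between these $a_h$, and they hold in $V$. So $\widetilde{G} \to G_k$ has an inverse. Hence $G_k$ acts on a locally finite tree whose vertex stabilizers are the conjugates of $V$. In particular, $G_k$ has the CMAP.

The normal subgroup $K = \gamma_{c_k+1}(\Sigma_k)$ of $G_k$ lies in the kernel of the retraction $\pi_{D_k}$, so that $K \cap V = \{e\}$. Thus $K$ acts freely on the tree and is a free group. If $D$ is finite, $\Sigma_k(D)/(\Sigma_k(D) \cap K)$ is a finite $2$-group. So $\Sigma_k(D) \cap K$ is a finitely generated free group, and its characteristic subgroups of $2$-power index have trivial intersection. Therefore $\Sigma_k(D)$ is residually a finite $2$-group. Using the retractions $\pi_D$, every non-trivial element of $\Sigma_k$ survives in a nilpotent quotient of $\Sigma_k$.
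\end{proof}

\subsection{The choice of the parameters}

Put $c_1 = 1$ and assume that $c_1,\ldots,c_k$ have been chosen. They determine $G_k$. By Lemma \ref{lem.Gk}, there is a multiplier $\psi_k$ on $G_k$ with $\|\psi_k\|_{\rm cb} \leq 1$ and $\psi_k \geq 1 - 2^{-k}$ on the ball of radius $k$ with respect to $a,s_1,s_2$. Apply Lemma \ref{lem.transfer} to $\psi_k$ and $\delta(|\supp \psi_k|)$, and let $E_k \subset G_k$ be the resulting finite set. Again by Lemma \ref{lem.Gk}, we can choose $c_{k+1} \geq c_k$ such that
$$E_k^{-1}E_k \cap \gamma_{c_{k+1}+1}(\Sigma_k) = \{e\} \; .$$
This defines the sequence $(c_j)$.

Because $c_j \geq c_{k+1}$ for all $j > k$, the kernel of $G_k \to G$ is contained in $\gamma_{c_{k+1}+1}(\Sigma_k)$. So $G_k \to G$ is injective on $E_k$. Lemma \ref{lem.transfer} provides multipliers $\vphi_k$ on $G$ that are $\delta(|\supp \vphi_k|)$-contractive and tend to $1$ pointwise. Hence $G$ has the lacunary approximation property. By Lemma \ref{lem.Gpp}, it is properly proximal.

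Let $G \actson (X,\mu)$ be a p.m.p.\ action and $B$ a Cartan subalgebra of $M = \rL^\infty(X) \rtimes G$. Theorem \ref{thm.tech} applies with $q = 1$ and $Q = M$, and gives $B \prec_M \rL^\infty(X)$. If the action is free and ergodic, $B$ is thus unitarily conjugate to $\rL^\infty(X)$. If $X$ is a point, $B$ has a minimal projection, which is impossible for a maximal abelian subalgebra of the diffuse algebra $\rL G$. This proves statement 1.

In statement 2, the group $H$ is non-amenable, so that $\Sigma \neq H \neq \theta(\Sigma)$. Since $\Sigma < G$, Theorem \ref{thm.HNN} applies. \qed

\section{Proof of Theorem \ref{thm.poly}}

A subgroup $W < \Gamma$ is \emph{commensurated} if $W \cap gWg^{-1}$ has finite index in $W$ for all $g \in \Gamma$. The next proposition extends the construction of \cite{OP08} and \cite[Section 5.5]{PV09} from normal to commensurated subgroups. For Baumslag--Solitar groups, the failure of Cartan-rigidity was known, see \cite{Me15}.

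\begin{proposition}\label{prop.comm}
A group $\Gamma$ that has an infinite abelian commensurated subgroup $W$ of infinite index is not Cartan-rigid.
\end{proposition}
\begin{proof}
Embed $W$ into a compact metrizable abelian group $K$ and let $W$ act on $Y = K \times [0,1]$ by translation in the first variable. Consider the co-induced action on
$$X = \{ x : \Gamma \to Y \mid x(gw) = w^{-1} \cdot x(g) \text{ for all } g \in \Gamma, w \in W \} \cong Y^{\Gamma/W} \; ,$$
given by $(h \cdot x)(g) = x(h^{-1}g)$. It preserves the product of the Haar and Lebesgue measures, and is ergodic because $\Gamma/W$ is infinite. Put $A = \rL^\infty(X)$ and $M = A \rtimes \Gamma$. Let $\ell \in A^W$ be the $[0,1]$-coordinate of $x(e)$. For $g \notin W$, we have $\ell \neq \si_g(\ell)$ almost everywhere, while $W$ acts freely on the $K$-coordinate of $x(e)$. So the action is essentially free.

Consider the abelian algebra $B = A^W \rtimes W$. An element of $M$ that commutes with $\ell$ belongs to $A \rtimes W$. If it also commutes with $\rL W$, its Fourier coefficients lie in $A^W$. So $B$ is maximal abelian. Since $W$ is infinite, $B \not\prec_M A$. A maximal abelian subalgebra is a Cartan subalgebra as soon as it is quasi-regular, see \cite[Section 1.4]{Po01}. So it suffices to find a self-adjoint generating set of elements $y \in M$ such that $By \subset \sum_i y_i B$ for finitely many $y_i \in M$.

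Let $\chi \in \widehat{K}$, $\beta \in \rL^\infty([0,1])$ and $g \in \Gamma$. The function $x \mapsto (\chi \ot \beta)(x(g))$ is an eigenfunction for the finite index subgroup $W \cap gWg^{-1}$ of $W$. It is therefore a finite sum of bounded $W$-eigenfunctions. So the $W$-eigenfunctions generate $A$, and each such eigenfunction $y$ satisfies $By = yB$.

Next fix $g \in \Gamma$ and put $W_1 = gWg^{-1}$, $W_0 = W \cap W_1$ and $B_0 = A^{W_0} \rtimes W_0$. We have $B \subset \sum_w u_wB_0$, where $w$ runs over representatives of $W/W_0$. The finite abelian group $W_1/W_0$ acts on $A^{W_0}$ and on $B_0$. For each of its characters $\chi$, choose a partial isometry $a_\chi$ of maximal support in the $\chi$-eigenspace of $A^{W_0}$. Every $b$ in the $\chi$-eigenspace of $B_0$ satisfies $b = a_\chi a_\chi^* b$ and $a_\chi^* b \in A^{W_1} \rtimes W_0 \subset u_gBu_g^*$. Altogether, $Bu_g \subset \sum_{w,\chi} u_w a_\chi u_g B$.
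\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.poly}]
The conditions are sufficient by Theorem \ref{thm.HNN}. If $H = \Sigma$ or $H = \theta(\Sigma)$, then $\Gamma$ is infinite and amenable. Its group measure space factors are hyperfinite \cite{Co76} and have Cartan subalgebras that are not unitarily conjugate \cite{Pa85}.

Assume now that \eqref{eq.finite} fails. Recall that a subgroup of a virtually polycyclic group has finite index if and only if it has the same Hirsch length. So a finite intersection of conjugates of $\Sigma$ with minimal Hirsch length is infinite and commensurated in $\Gamma$. We can therefore choose an infinite subgroup $L < \Sigma$ that is commensurated in $\Gamma$ and has minimal Hirsch length among such subgroups.

Among the finite index subgroups $W < L$, choose one for which the Hirsch length of $[W,W]$ is minimal. This length is smaller than that of $L$, because some finite index subgroup of $L$ surjects onto $\Z$. We may assume that $W$ is torsion-free. For $g \in \Gamma$, minimality implies that the commutator subgroup of $W \cap gWg^{-1}$ has finite index in $[W,W]$. So $[W,W]$ is commensurated in $\Gamma$. By the choice of $L$, it is finite, and hence trivial. So $W$ is infinite, abelian and commensurated. It has infinite index because $W < \Sigma$, and Proposition \ref{prop.comm} applies.
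\end{proof}

\begin{remark}\label{rem.abelian}
Theorem \ref{thm.poly} fails for infinitely generated abelian groups $\Sigma$. Let $R$ be the right-angled Coxeter group with generators $a_{n,h}$, $n \geq 1$, $h \in \F_2$, in which $a_{n,h}$ and $a_{m,h'}$ commute when $|h^{-1}h'| \leq n+m$. Put $G = R \rtimes \F_2$.

Every defining relation is conjugate to a relation between generators $a_{n,h}$ with $|h| \leq n$. As in the first paragraph of the proof of Lemma \ref{lem.Gk}, the subgroup $\langle \F_2, a_{1,e},\ldots,a_{N,e} \rangle$ is therefore an HNN extension, with two stable letters, of the finite group $\langle a_{n,h} \mid |h| \leq n \leq N \rangle$. So $G$ has the CMAP.

For $g = wh$ with $w \in R$ and $h \in \F_2$, let $a_{n_1,h_1} \cdots a_{n_l,h_l}$ be a reduced word for $w$. It is unique up to the order of its letters, and multiplying $w$ by a generator adds or deletes one letter. Let $C(g)$ be the subtree spanned by $e,h,h_1,\ldots,h_l$. Then $\nu_g = 1_{C(g)} + \sum_i n_i 1_{\{h_i\}}$ satisfies the hypotheses of Lemma \ref{lem.pp}. So $G$ is properly proximal.

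Consider the infinite abelian groups $\Sigma^{(j)} = \langle a_{n,h} \mid |h| + j \leq n \rangle$ and put $\Sigma = \Sigma^{(0)}$. By Theorem \ref{thm.HNN}, the group $\Gamma = \HNN(G,\Sigma,\id)$ is Cartan-rigid. The generators $t$ and $a_{n,e}$ of $\Gamma$ centralize $\Sigma$, while $s_i^{\pm 1}$ conjugates $\Sigma^{(j+1)}$ into $\Sigma^{(j)}$. So every finite intersection of conjugates of $\Sigma$ contains some $\Sigma^{(j)}$, and \eqref{eq.finite} fails.
\end{remark}

\end{document}
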